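\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cH}{\mathscr H}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\GW}{G_{\mathrm{WP}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\title{Positive energy representations of the Virasoro group\\ and of its Weil--Petersson completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

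\begin{abstract}
We classify the positive energy unitary representations of the Virasoro group with no continuity assumption beyond the existence of the energy operator. All of them extend to a central extension of the group of Weil--Petersson homeomorphisms of the circle, for which the same classification holds. This group is exactly the closure of the Virasoro group in its positive energy representations.
\end{abstract}

\section{Introduction}

The Virasoro group $\mathsf{Vir}$ is the simply connected central extension of the group $\Diff(S^1)_+$ of smooth orientation-preserving diffeomorphisms of the circle. A unitary representation of $\mathsf{Vir}$ has \emph{positive energy} when the generator of the rotations is bounded below. The basic examples are the irreducible highest weight representations $\pi_{c,h}$ \cite{GW,KR}. Neeb and Salmasian \cite{NS} proved that every \emph{smooth} positive energy representation is an essentially unique direct integral of the $\pi_{c,h}$. Zellner \cite{Ze} then showed that strong continuity can replace smoothness.

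These representations also extend to some non-smooth diffeomorphisms. Carpi, Del Vecchio, Iovieno and Tanimoto \cite{CDIT} extended the projective positive energy representations to the Sobolev groups $\mathcal D^s(S^1)$ for $s>3$, hence to $C^4$-diffeomorphisms. For certain representations with integer $c$, the range $s>2$ was reached in \cite{DIT}. As far as we know, these are the best results to date. In \cite[Sec.~5]{CDIT} it is asked how far the regularity can be lowered, and whether the extension can be made a multiplier representation for the Bott cocycle.

In this paper we remove the continuity hypothesis from the classification and answer both questions. Let $\WP(S^1)$ be the group of absolutely continuous circle homeomorphisms $\phi$ with $\log\phi'\in H^{1/2}$. By \cite{Sh}, this is the Weil--Petersson class of Teichm\"uller theory \cite{TT}. The Bott cocycle defines a Polish group $\mathsf{Vir}_{\WP}$, a central extension of $\WP(S^1)$ in which $\mathsf{Vir}$ is dense. Our main results are Theorems \ref{main} and \ref{max}, which give the following.
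\begin{itemize}
\item[(a)] Every positive energy representation of the \emph{abstract} group $\mathsf{Vir}$ or $\mathsf{Vir}_{\WP}$ is continuous, and is an essentially unique direct integral of the $\pi_{c,h}$. The two groups have the same positive energy representations. In particular, these representations extend to all Sobolev exponents $s>3/2$, for every central charge.
\item[(b)] For every nontrivial $\pi_{c,h}$, the closure of $\Diff(S^1)_+$ in the projective unitary group is $\WP(S^1)$, as a topological group.
\item[(c)] A nontrivial $\pi_{c,h}$ extends projectively to the diffeomorphisms of H\"older class $C^r$ if and only if $r>3/2$, even if discontinuous extensions are allowed.
\end{itemize}

The proofs rest on two ideas. First, the highest weight matrix coefficient of $\pi_{c,h}$ is multiplicative in $(c,h)$. It can therefore be computed in Fock space, where it is controlled in both directions by the $H^{1/2}$-norm of $\log\phi'$. Our formula is a variant of Neretin's formula for canonical cocycles \cite{Ner}, which uses the same Fock realizations. For the free boson, the role of $\WP(S^1)$ is already visible from Shale's theorem and the Hilbert--Schmidt criterion of \cite{TT}; see also \cite{AST}.

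Second, continuity of the rotations alone controls commutators supported in very small intervals. Positivity of the energy spreads this control to all intervals, by an argument of Reeh--Schlieder type. Storing a sequence in a single homeomorphism is a device from \cite{RS,Man,Av}. We also use a commutator identity from \cite{BIP}, and an infinite repetition argument in the spirit of Mather and Tsuboi \cite{Mat,Ts}.

Section \ref{sec-group} introduces $\mathsf{Vir}_{\WP}$ and proves the factorization lemmas that we need. Section \ref{sec-ext} extends continuous representations to $\mathsf{Vir}_{\WP}$ and recovers the topology of this group from them. Section \ref{sec-auto} proves automatic continuity, and Section \ref{sec-main} contains the main theorems.

\section{The Weil--Petersson completion}\label{sec-group}

Let $H^{1/2}$ be the space of real $2\pi$-periodic functions $u=\sum\hat u_ne^{inx}$ for which
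\begin{equation}\label{douglas}
\|u\|^2:=\sum_{n>0}n|\hat u_n|^2=\frac1{8\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}\frac{|u(x)-u(y)|^2}{|e^{ix}-e^{iy}|^2}\,dx\,dy
\end{equation}
is finite, with norm $\|u\|+|\hat u_0|$. Set $V:=H^{1/2}/\R$. The form $\omega(u,v):=\int_0^{2\pi}u\,dv$ extends continuously to $V$. It vanishes on pairs of functions with disjoint supports.

Let $\WP_+$ be the set of increasing, locally absolutely continuous homeomorphisms $\phi$ of $\R$ such that $\phi(x+2\pi)=\phi(x)+2\pi$ and $\log\phi'\in H^{1/2}$. Let $\Diff_+$ be the subset of smooth diffeomorphisms, and set $r_t(x):=x+t$. We topologize $\WP_+$ by the map $\phi\mapsto(\phi(0),\log\phi')\in\R\times V$. The next lemma is essentially known \cite{TT,Sh}. We include a proof adapted to this description.

\begin{lem}\label{wp}
\begin{itemize}
\item[\upshape(i)] The map $u\mapsto e^u$ is continuous from $H^{1/2}$ to $L^p(0,2\pi)$ for every $p<\infty$. Hence $\WP_+\to\R\times V$ is bijective, and $\phi_n\to\phi$ implies $\phi_n'\to\phi'$ in $L^2$.
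\item[\upshape(ii)] The operators $P_\phi u:=u\circ\phi$ on $V$ are invertible and preserve $\omega$. The maps $\phi\mapsto P_\phi^{\pm1}$ are locally bounded and strongly continuous.
\item[\upshape(iii)] $\WP_+$ is a Polish group, and $\Diff_+$ is dense in it.
\end{itemize}
\end{lem}

\begin{proof}
(i) The space $H^{1/2}$ embeds in BMO and in every $L^p$. By the John--Nirenberg inequality there is a $\delta>0$ such that
\[
\int_Ie^{|w-w_I|}\le2|I|\quad\text{whenever }\|w\|\le\delta\text{ and }|I|\le2\pi,
\]
where $w_I$ is the mean of $w$ on the interval $I$. Near a given point of $H^{1/2}$ we can write $u=f+w$, with $f$ a fixed trigonometric polynomial and $w$ of norm at most $\delta/p$. So $e^u$ is locally bounded in every $L^p$. Continuity follows from $|e^u-e^v|\le|u-v|(e^u+e^v)$.

(ii) Write $\log\phi'=f+w$ as above, and let $I_\pm$ be the two halves of $I$. Then
\[
\int_{I_+}e^w\le2|I|e^{w_I},\qquad \int_{I_-}e^w\ge |I_-|^2\Big(\int_{I_-}e^{-w}\Big)^{-1}\ge\tfrac18|I|e^{w_I},
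\]
and the same holds with $I_\pm$ exchanged. So $\phi$ is quasisymmetric, with a locally bounded constant. A quasisymmetric map acts on $V$ by an invertible operator that preserves $\omega$, and the norms of this operator and its inverse are bounded in terms of that constant \cite{NaSu}. If $u$ is smooth and $\phi_n\to\phi$, then $u\circ\phi_n\to u\circ\phi$ in $H^1$ by (i). With local boundedness this gives strong continuity of $P_\phi$. For the inverses, use $P_{\phi_n}^{-1}-P_\phi^{-1}=P_{\phi_n}^{-1}(P_\phi-P_{\phi_n})P_\phi^{-1}$.

(iii) Since $\phi'>0$ almost everywhere, $\phi^{-1}$ is absolutely continuous. Now apply (ii) to $\log(\phi\psi)'=P_\psi\log\phi'+\log\psi'$ and $\log(\phi^{-1})'=-P_\phi^{-1}\log\phi'$. Density holds because smooth functions are dense in $V$.
\end{proof}

By Lemma \ref{wp}, the Bott cocycle $B(\phi,\psi):=\frac12\omega(P_\psi\log\phi',\log\psi')$ is continuous on $\WP_+\times\WP_+$. We set
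\[
\GW:=\mathsf{Vir}_{\WP}:=\WP_+\times\R,\qquad(\phi,a)(\psi,b):=(\phi\psi,\,a+b+B(\phi,\psi)).
\]
This is a Polish group. Its dense subgroup $G:=\Diff_+\times\R$ is $\mathsf{Vir}$. Unless stated otherwise, $G$ carries its usual Fr\'echet topology, which is also Polish. Set
\[
H:=\{(r_t,a):t,a\in\R\},\qquad Z:=\{(r_{2\pi k},a):k\in\Z,\ a\in\R\}.
\]
Then $Z$ is central, $G/Z=\Diff(S^1)_+$ and $\GW/Z=\WP(S^1)$.

\subsection{Four factorization lemmas}

From now on, $K$ denotes either $G$ or $\GW$. An \emph{interval} is a compact interval $I$ with $0<|I|<2\pi$, identified with its image in the circle. Let $K_I$ be the group of elements $(\phi,a)\in K$ supported in $I$, that is, with $\phi=\id$ outside $I+2\pi\Z$. Elements with disjoint supports commute in $K$, because $B$ vanishes on such pairs. We write $[x,y]:=xyx^{-1}y^{-1}$. A \emph{bump function} is a smooth, non-negative function that is not identically zero.

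\begin{lem}\label{frag}
Set $E_1:=[-2,2]$ and $E_2:=[1,2\pi-1]$. If $g_n\to\one$ in $K$, then for large $n$ we have $g_n=g_{n,1}g_{n,2}$, where $g_{n,j}\to\one$ in $K_{E_j}$.
\end{lem}

\begin{proof}
Let $\eta$ be a smooth function supported in $(-2,2)$ and equal to $1$ on $[-1,1]$. Let $\eta_\pm$ be bump functions supported in $\pm(1,2)$. For $\phi$ near $\id$, define $\phi_1$ supported in $E_1$ by
\[
\log\phi_1'=\eta\log\phi'+s_-\eta_-+s_+\eta_+,
\]
where $s_\pm$ are chosen so that $\phi_1(\pm1)=\phi(\pm1)$ and $\phi_1(\pm2)=\pm2$. The relevant integrals are strictly increasing in $s_\pm$. So by Lemma \ref{wp}(i) these numbers exist and tend to $0$ as $\phi\to\id$. Thus $\phi_1\to\id$. Also $\phi_1=\phi$ on $[-1,1]$, so $\phi_1^{-1}\phi$ is supported in $E_2$.
\end{proof}

\begin{lem}\label{bip}
Let $U$ be a $\one$-neighborhood in $K_I$. Then there is an interval $J\subseteq I$ with the following property. For every $m\in\N$ there is a $\one$-neighborhood $U_m\subseteq K_J$ such that every product of $m$ commutators of elements of $U_m$ is a product of two commutators of elements of $U$.
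\end{lem}

\begin{proof}
Choose a non-central $F\in U$ and an interval $J\subseteq I$ with $F(J)\cap J=\varnothing$. Then the intervals $F^j(J)$, $j\ge0$, are pairwise disjoint. Write $x^{(j)}:=F^jxF^{-j}$. Given $g_j=[x_j,y_j]$ with $x_j,y_j\in K_J$, set $k:=\prod_{j=0}^{m-1}(g_{j+1}\cdots g_m)^{(j)}$. As in \cite{BIP}, we have $[k,F]=g_1\cdots g_m\prod_{j=1}^m(g_j^{-1})^{(j)}$, so that
\[
g_1\cdots g_m=[k,F]\,\Big[\prod_{j=1}^mx_j^{(j)},\ \prod_{j=1}^my_j^{(j)}\Big].
\]
For fixed $m$, all entries other than $F$ tend to $\one$ with the $x_j$ and $y_j$.
\end{proof}

The next lemma is a variant of \cite[Lem.~2.3]{Av}.

\begin{lem}\label{herman}
There are intervals $E_1',E_2'$ with the following property. If $g_n\to\one$ in $G$, then for large $n$ we have $g_n=h_n[x_{n,2},y_{n,2}][x_{n,1},y_{n,1}]$, where $h_n\to\one$ in $H$ and $x_{n,j},y_{n,j}\to\one$ in $G_{E_j'}$.
\end{lem}

\begin{proof}
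We use Herman's local conjugacy theorem \cite[Annexe]{He}: if $\alpha/2\pi$ is Diophantine, then every $\phi\in\Diff_+$ near $\id$ can be written as $\phi=r_\lambda[\psi,r_\alpha]$, with $(\lambda,\psi)\to(0,\id)$ as $\phi\to\id$. Let $g_n=(\phi_n,a_n)$. Letting Diophantine angles $\alpha_n$ tend to $0$ slowly enough, we get $\phi_n=r_{\lambda_n}[\psi_n,r_{\alpha_n}]$ with $\lambda_n\to0$ and $\psi_n\to\id$. Factor $\psi_n=\psi_{n,1}\psi_{n,2}$ by Lemma \ref{frag}. Then
\[
[\psi_n,r_{\alpha_n}]=\psi_{n,1}[\psi_{n,2},r_{\alpha_n}]\psi_{n,1}^{-1}\cdot[\psi_{n,1},r_{\alpha_n}].
\]
Let $E_j'$ contain $E_j$ in its interior. Let $R_j^t$ be the flow of a vector field that is supported in the interior of $E_j'$ and equals $\partial_x$ near $E_j$. For large $n$ we have $[\psi_{n,j},r_{\alpha_n}]=[\psi_{n,j},R_j^{\alpha_n}]$, and the conjugates of $\psi_{n,2}$ and $R_2^{\alpha_n}$ by $\psi_{n,1}$ are supported in $E_2'$. Lift the four entries to $G$ with central coordinate $0$. The remaining factor $h_n$ lies in $H$ and tends to $\one$.
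\end{proof}

For $\GW$, a self-similar construction takes the place of Herman's theorem.

\begin{lem}\label{tree}
Let $K=\GW$, and let $U$ be an open $\one$-neighborhood in $K_{[-1,1]}$. Then there is an interval $J$ such that every $g\in K_J$ close enough to $\one$ can be written as $g=z[x,y][x',y']$ with $x,y,x',y'\in U$ and $z\in Z$, where $z\to\one$ as $g\to\one$.
\end{lem}

\begin{proof}
\textbf{Step 1.} We find $\delta>0$ and $(S_1,0),(S_2,0)\in U$ such that
\[
S_j(x)=\tfrac15\big(x+3(-1)^j\delta\big)\quad\text{for }|x|\le\delta .
\]
Points have zero $H^{1/2}$-capacity. So there are even smooth functions $\eta_k$, supported in $[-\frac12,\frac12]$ and equal to $1$ near $0$, that tend to $0$ in $H^{1/2}$. Let $\eta$ be an even bump function supported in $\{\frac12<|x|<1\}$. For suitable $s_k\to0$, the function $\exp(-\eta_k\log5+s_k\eta)$ is the derivative of an odd diffeomorphism supported in $[-1,1]$. These diffeomorphisms equal $x/5$ near $0$ and tend to $\id$ in $\WP_+$. Fix a large $k$, and compose with the flow at times $\pm3\delta/5$ of a cut-off of $\partial_x$, with $\delta$ small.

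Set $J:=[-\delta/5,\delta/5]$. For a word $w=j_1\cdots j_n$ in the letters $1,2$, set $S_w:=S_{j_n}\cdots S_{j_1}$ and $|w|:=n\ge0$. Each $S_w$ is affine on $[-\delta,\delta]$. The sets $J$, $S_1[-\delta,\delta]$ and $S_2[-\delta,\delta]$ are disjoint subsets of $[-\delta,\delta]$, so the intervals $S_wJ$ are pairwise disjoint.

\textbf{Step 2.} For $u$ supported in $[-1,1]$, regarded as a function on $\R$ with compact support, set
\[
[u]^2:=\iint_{\R^2}\frac{|u(x)-u(y)|^2}{|x-y|^2}\,dx\,dy.
\]
By \eqref{douglas}, this norm is equivalent to $\|u\|$. It is invariant under affine changes of variable. For functions with disjoint supports we have $[\sum u_k]^2\le2\sum[u_k]^2$, because at most two of the differences $u_k(x)-u_k(y)$ are nonzero.

Let $g=(\phi,a)\in K_J$ be near $\one$, and set $u:=\log\phi'$. Fix a bump function $\beta$ supported in $J$. For $0\le t\le1$ set $u_t:=tu+s(t)\beta$, where $s(t)$ is determined by $\int_Je^{u_t}=|J|$. By Lemma \ref{wp}(i), $s(t)$ exists and is uniformly small, $s(0)=s(1)=0$, and
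\[
s'(t)=-\int_Jue^{u_t}\Big/\int_J\beta e^{u_t}=O([u]).
\]
Let $\phi_t$ be supported in $J$ with $\log\phi_t'=u_t$, so that $\phi_0=\id$ and $\phi_1=\phi$. Since $\log(\phi_{t'}\phi_t^{-1})'=P_{\phi_t}^{-1}(u_{t'}-u_t)$, Lemma \ref{wp}(ii) gives a constant $M$, independent of $g$, with
\[
[\log(\phi_{t'}\phi_t^{-1})']\le M|t'-t|\,[u].
\]

\textbf{Step 3.} Assign $[0,1]$ to the empty word. If $[t,t']$ is assigned to $w$, assign its right half to $w1$ and its left half to $w2$, and set $\psi_w:=\phi_{t'}\phi_t^{-1}$. Then $\psi_\varnothing=\phi$, $\psi_w=\psi_{w1}\psi_{w2}$ and $[\log\psi_w']\le M2^{-|w|}[u]$. Define
\[
f_j:=\prod_wS_w\psi_{wj}S_w^{-1}\qquad(j=1,2).
\]
The factors have disjoint supports. By Step 2 the products converge in $\WP_+$, and
\[
[\log f_j']^2\le2M^2\sum_{n\ge0}2^n4^{-n-1}[u]^2=M^2[u]^2 .
\]
Since $S_jS_w=S_{wj}$, we have
\[
f_1f_2=\prod_wS_w\psi_wS_w^{-1}=\phi\cdot S_1f_1S_1^{-1}\cdot S_2f_2S_2^{-1}.
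\]
It follows that $\phi=f_1[f_2,S_2]f_1^{-1}\cdot[f_1,S_1]$. Lift $f_j$ and $S_j$ to $K$ with central coordinate $0$. As $g\to\one$ we have $f_j\to\one$. So the entries $f_1f_2f_1^{-1}$, $f_1S_2f_1^{-1}$, $f_1$, $S_1$ eventually lie in $U$. Both commutators tend to $\one$, and hence so does the central factor $z$.
\end{proof}

\section{Continuous positive energy representations}\label{sec-ext}

\begin{dfn}\label{pe}
A \emph{positive energy representation} of $K$ is a homomorphism of abstract groups $\pi:K\to\mathrm U(\cH)$ with the following property. For some $\alpha\in\R$ we have $\pi(r_t,\alpha t)=e^{itA}$ for all $t\in\R$, with $A$ self-adjoint and bounded below.
\end{dfn}

Continuity of a representation always refers to the strong operator topology. For a continuous representation $\pi$, define $C$ and $L_0$ by
\[
\pi(\id,a)=e^{-iaC/24\pi},\qquad\pi(\rho_t)=e^{itL_0},\qquad\text{where }\rho_t:=(r_t,-\pi t).
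\]
This is the normalization in which $[L_m,L_n]=(m-n)L_{m+n}+\frac{C}{12}(m^3-m)\delta_{m,-n}$ (cf.\ \cite{FH}). If $\pi$ also has positive energy, then $L_0\ge0$. Indeed, $L_0$ is bounded below on each bounded spectral subspace of $C$. It is also the elliptic generator of a unitary representation of $\widetilde{\mathrm{SL}}_2(\R)$, and such a generator is non-negative if it is bounded below.

Let $\widehat H_+\subseteq[0,\infty)^2$ be the set of unitarizable highest weights $\chi=(c,h)$. Let $(\pi_\chi,\cH_\chi)$ be the corresponding irreducible representation of $G$, with unit highest weight vector $v_\chi$. We recall from \cite{KR} that $c>0$ unless $\chi=(0,0)$, that $\mathrm{Spec}\,L_0\subseteq h+\N_0$ with $h$ a simple eigenvalue, and that
\begin{equation}\label{norms}
\|L_{-1}v_\chi\|^2=2h,\qquad\|L_{-2}v_\chi\|^2=4h+c/2 .
\end{equation}
For a finite Borel measure $\mu$ on $\widehat H_+$, set $\pi_\mu:=\int^\oplus\pi_\chi\,d\mu(\chi)$. Here the measurable structure is generated by the sections $\chi\mapsto\pi_\chi(g)v_\chi$. Our starting point is the following result.\footnote{In \cite[Sec.~4]{NS} the rotations are lifted to $(r_t,0)$, which replaces $L_0$ by $L_0-C/24$. The argument there uses only that the energy is bounded below on bounded spectral subspaces of $C$, so it covers both normalizations.}

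\begin{thm}[{\cite{NS}, \cite[Thm~2.18]{Ze}}]\label{known}
Every continuous positive energy representation of $G$ on a separable Hilbert space has the form
\begin{equation}\label{dec}
\pi\cong\pi_{\mu_1}\oplus2\pi_{\mu_2}\oplus3\pi_{\mu_3}\oplus\cdots\oplus\infty\,\pi_{\mu_\infty},
\end{equation}
where the $\mu_n$ are mutually singular finite measures on $\widehat H_+$, unique up to equivalence.
\end{thm}

Since $G$ is separable, every continuous unitary representation is a direct sum of separable ones. We will also use the following consequence.

\begin{lem}\label{lowest}
Let $\pi$ be a continuous positive energy representation of $G$ with $L_0\ge h$. Let $v$ be a unit vector with $Cv=cv$ and $L_0v=hv$. Then $v$ is a highest weight vector of a copy of $\pi_{c,h}$.
\end{lem}

\begin{proof}
Decompose the subrepresentation generated by $v$ as in \eqref{dec}. Almost all weights $(c',h')$ satisfy $h'\ge h$. The section $v$ vanishes almost everywhere outside the set where $c'=c$ and $h\in h'+\N_0$. So $v$ is concentrated at $(c,h)$, and lies in the lowest eigenspace of $L_0$ there.
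\end{proof}

\subsection{The highest weight matrix coefficient}

Set $\Phi_\chi(g):=\la\pi_\chi(g)v_\chi,v_\chi\ra$. Applying Lemma \ref{lowest} to $v_\chi\otimes v_{\chi'}$ gives
\begin{equation}\label{mult}
\Phi_\chi\Phi_{\chi'}=\Phi_{\chi+\chi'}\qquad\text{for }\chi,\chi'\in\widehat H_+ .
\end{equation}

We recall some standard facts about the free boson \cite{Be,Se}; see also \cite[Sec.~2]{Ner}. Consider the Fock space of the oscillators $[\mathsf a_m,\mathsf a_n]=m\delta_{m,-n}$, with $\mathsf a_n^*=\mathsf a_{-n}$ and a vacuum vector $\Omega$ annihilated by $\mathsf a_n$ for $n>0$. The Weyl operators $W(u):=\exp(i\sum_{n\ne0}\hat u_n\mathsf a_n)$ depend strongly continuously on $u\in V$, and
\begin{equation}\label{weyl}
W(u)W(v)=e^{-i\omega(u,v)/4\pi}W(u+v),\qquad\la W(u)\Omega,\Omega\ra=e^{-\|u\|^2/2}.
\end{equation}
The Fock space carries a continuous positive energy representation $\Gamma$ of $G$ with $C=1$ and $L_0\Omega=0$, such that
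\begin{equation}\label{cov}
\Gamma(g)^{-1}W(u)\Gamma(g)=W(P_\phi u)\qquad\text{for }g=(\phi,a).
\end{equation}
The vector $\Gamma(g)^{-1}\Omega$ is a nonzero multiple of a Gaussian vector $\exp\big(\frac12\sum_{m,n>0}T_{mn}\mathsf a_{-m}\mathsf a_{-n}/\sqrt{mn}\big)\Omega$, where $T$ is a symmetric matrix with $\|T\|<1$. Hence $\Phi_{1,0}(g)=\la\Gamma(g)\Omega,\Omega\ra\ne0$. Pairing this vector with the coherent vector $W(u)\Omega$ gives
\begin{equation}\label{gauss}
\la\Gamma(g)W(u)\Omega,\Omega\ra=\Phi_{1,0}(g)\,e^{q_g(u)},\qquad q_g(u):=-\tfrac12\|u\|^2-\tfrac12\sum_{m,n>0}\overline{T_{mn}}\sqrt{mn}\,\hat u_{-m}\hat u_{-n}.
\end{equation}
Thus $q_g$ is homogeneous of degree two, $\re q_g\le0$, and $|q_g(u)|\le\|u\|^2$.

\begin{prp}\label{formula}
For $g=(\phi,a)\in G$, set $m(\phi):=\int_0^{2\pi}(\phi(x)-x)\,dx$ and
\[
\Lambda_1(g):=-\frac{ia}{2\pi}+q_g(\log\phi'),\qquad\Lambda_0(g):=\frac{i\,m(\phi)}{4\pi}+q_g(\phi-\id).
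\]
Then for every $(c,h)\in\widehat H_+$,
\begin{equation}\label{Phi}
\Phi_{c,h}=\exp\Big(\frac c{12}\Lambda_1+\Big(2h-\frac c{12}\Big)\Lambda_0\Big).
\end{equation}
\end{prp}

\begin{proof}
The maps $b_1(\phi):=\log\phi'$ and $b_0(\phi):=\phi-\id$ satisfy $b_j(\phi\psi)=P_\psi b_j(\phi)+b_j(\psi)$. Moreover,
\[
\omega(P_\psi b_1(\phi),b_1(\psi))=2B(\phi,\psi),\qquad\omega(P_\psi b_0(\phi),b_0(\psi))=m(\phi)+m(\psi)-m(\phi\psi).
\]
By \eqref{weyl} and \eqref{cov}, for $s\ge0$ the formulas
\[
\Gamma_{1,s}(g):=e^{-isa/2\pi}\,\Gamma(g)W(\sqrt s\,b_1(\phi)),\qquad\Gamma_{0,s}(g):=e^{is\,m(\phi)/4\pi}\,\Gamma(g)W(\sqrt s\,b_0(\phi))
\]
therefore define continuous representations of $G$. In both of them $\rho_t$ acts by $e^{ist/2}\Gamma(\rho_t)$. Their central charges are $1+12s$ and $1$, respectively.

Set $\chi_\circ:=(1,0)$, $\lambda_1:=(12,\frac12)$ and $\lambda_0:=(0,\frac12)$. Lemma \ref{lowest} and \eqref{gauss} give
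\[
\Phi_{\chi_\circ+s\lambda_j}=\Phi_{\chi_\circ}e^{s\Lambda_j}\qquad\text{for }s\ge0,\ j=0,1.
\]
Now write $\chi=(c,h)=s_1\lambda_1+s_0\lambda_0$, so that $s_1=c/12$ and $s_0=2h-c/12$. Choose $N\ge|s_0|+|s_1|$, and apply \eqref{mult} to both sides of
\[
\chi+(\chi_\circ+N\lambda_0)+(\chi_\circ+N\lambda_1)=(\chi_\circ+(N+s_0)\lambda_0)+(\chi_\circ+(N+s_1)\lambda_1).
\]
Cancelling the nowhere vanishing factor $\Phi_{\chi_\circ}^2e^{N(\Lambda_0+\Lambda_1)}$ yields \eqref{Phi}.
\end{proof}

\subsection{Extension to $\GW$}

\begin{prp}\label{extend}
Every continuous positive energy representation of $G$ extends uniquely to a continuous representation of $\GW$. The extension of $\pi_\mu$ is the direct integral of the extensions of the $\pi_\chi$.
\end{prp}

\begin{proof}
Let $g_n=(\phi_n,a_n)\in G$ tend to $\one$ in $\GW$. Then $a_n\to0$ and $\|\log\phi_n'\|\to0$, and $\phi_n-\id\to0$ in $H^1$ by Lemma \ref{wp}(i). Since $|q_g(u)|\le\|u\|^2$, we get $\Lambda_j(g_n)\to0$. By \eqref{Phi}, $\pi_\chi(g_n)v_\chi\to v_\chi$. The same applies to $k^{-1}g_nk$ for every $k\in G$. As $v_\chi$ is cyclic, $\pi_\chi(g_n)\to\one$ strongly. By Theorem \ref{known} and dominated convergence, $\pi(g_n)\to\one$ for every continuous positive energy representation $\pi$.

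Thus $\pi$ is continuous for the topology that $G$ inherits from $\GW$. If $g_n\in G$ tends to $g\in\GW$, then $\pi(g_n)$ and $\pi(g_n)^{-1}$ are both strongly Cauchy. So $\pi(g_n)$ converges to a unitary operator that depends only on $g$, and this defines the continuous extension. The last statement follows by dominated convergence.
\end{proof}

We use the same symbols for the extensions. The next proposition is a converse.

\begin{prp}\label{converse}
Let $\pi$ be a nontrivial continuous positive energy representation of $\GW$. Suppose that $\zeta_n\pi(g_n)\to\one$ strongly, where $g_n\in\GW$ and $|\zeta_n|=1$. Then $g_nZ\to\one$ in $\WP(S^1)$.
\end{prp}

\begin{proof}
It is enough to prove the conclusion along a subsequence. By density of $G$ we may assume that $g_n=(\phi_n,a_n)\in G$.

\textbf{Step 1.} We reduce to $\pi=\pi_{c,h}$ with $c,h>0$. By Theorem \ref{known}, $\pi$ contains some $\pi_\mu$ with $\mu$ not concentrated at $(0,0)$. Consider the sections $\chi\mapsto\pi_\chi(k)v_\chi$, with $k$ in a countable dense subset of $G$. They are total in each fiber. So after passing to a subsequence, $\zeta_n\pi_\chi(g_n)\to\one$ strongly for almost every $\chi$. Fix such a $\chi=(c,h)$ with $c>0$.

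If $h=0$, then by \eqref{norms} the two lowest eigenvalues of $L_0$ are $0$ and $2$, and the first is simple. So the lowest eigenvalue in the exterior square of $\pi_{c,0}$ is $2$. By Lemma \ref{lowest}, this square contains $\pi_{2c,2}$. We then replace $\chi$ by $(2c,2)$ and $\zeta_n$ by $\zeta_n^2$.

\textbf{Step 2.} By \eqref{Phi} we have $|\Phi_{c,h}|=|\Phi_{1,0}|^c\,e^{2h\re\Lambda_0}$. Both factors are at most $1$, and $|\Phi_{c,h}(g_n)|\to1$. Hence $|\Phi_{1,0}(g_n)|\to1$ and $\re\Lambda_0(g_n)\to0$. Since $\re\Lambda_1=\re\Lambda_0+12\log|\Phi_{1,0}|$, also $\re\Lambda_1(g_n)\to0$.

Set $u_n:=\log\phi_n'$. By \eqref{gauss}, the inner products of both $\Omega$ and $W(u_n)\Omega$ with the unit vector $\Gamma(g_n)^{-1}\Omega$ tend to $1$ in modulus. Therefore $e^{-\|u_n\|^2/2}=|\la W(u_n)\Omega,\Omega\ra|\to1$, that is, $\|u_n\|\to0$.

\textbf{Step 3.} With $\theta_n:=\phi_n(0)$, Step 2 gives $g_n\in\rho_{\theta_n}k_nZ$, where $k_n\to\one$ in $\GW$. So $e^{i\theta_nL_0}\to\one$ up to scalar factors. Both $h$ and $h+1$ are eigenvalues of $L_0$ by \eqref{norms}, so $e^{i\theta_n}\to1$.
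\end{proof}

\section{Automatic continuity}\label{sec-auto}

Throughout this section, $(\pi,\cH)$ is a positive energy representation of the abstract group $K$, where $K=G$ or $K=\GW$. The space $\cH$ need not be separable. We write $\tau_t:=(r_t,\alpha t)$ for the one-parameter group in Definition \ref{pe}.

\begin{lem}\label{center}
The restriction of $\pi$ to $H$ is continuous.
\end{lem}

\begin{proof}
For $n=1,2$, let $\mathfrak l_n\cong\mathfrak{sl}_2(\R)\oplus\R$ be the Lie algebra spanned by $\partial_x$, $\cos(nx)\partial_x$, $\sin(nx)\partial_x$ and the center. The corresponding four-dimensional subgroup of $G$ contains $H$. The commutator algebra of $\mathfrak l_n$ contains exactly one lift of $\partial_x$, namely the one corresponding to $L_0+\frac{n^2-1}{24}C$.

So we can choose $n$ such that the generator $\xi$ of $\tau_t$ lies in neither summand of $\mathfrak l_n$. The conjugates of $\xi$ span an ideal, which must then be all of $\mathfrak l_n$. Choose $k_1,\dots,k_4$ in the subgroup such that the $\mathrm{Ad}(k_i)\xi$ form a basis. Then $(t_1,\dots,t_4)\mapsto\prod_ik_i\tau_{t_i}k_i^{-1}$ is a chart at $\one$, and $\pi$ is continuous in this chart.
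\end{proof}

\begin{lem}\label{hump}
For every $v\in\cH$ and $\eps>0$, there are an interval $I$ and a $\one$-neighborhood $U\subseteq K_I$ such that $\|\pi([x,y])v-v\|\le\eps$ for all $x,y\in U$.
\end{lem}

\begin{proof}
Set $I_n:=10^{-n}[1,\frac{11}{10}]$ and $t_n:=2\cdot10^{-n}$. If the statement fails, then for each $n$ there are $x_n,y_n\in K_{I_n}$, arbitrarily close to $\one$, with $\|\pi([x_n,y_n])v-v\|>\eps$. Set $y_n':=\tau_{t_n}^{-1}y_n\tau_{t_n}$. As $K$ is completely metrizable, we can choose these elements inductively so that the products
\[
x:=x_1x_2\cdots,\qquad y:=y_1'y_2'\cdots
\]
converge in $K$.

The support of $y_k'$ lies in $I_k-t_k\subseteq(-1,0)$, so $[x,y]=\one$. The interval $I_k-t_k+t_n$ lies in $(-1,0)$ if $k<n$, equals $I_n$ if $k=n$, and lies in $10^{-n}[\frac{19}{10},2]$ if $k>n$. Hence it meets $I_l$ only when $k=l=n$. Computing with finite products and passing to the limit, we get
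\[
[x,\tau_{t_n}y\tau_{t_n}^{-1}]=[x_n,y_n].
\]
Since $\pi(\tau_{t_n})\to\one$ strongly, it follows that $\pi([x_n,y_n])\to[\pi(x),\pi(y)]=\one$. This is a contradiction.
\end{proof}

The lower bound on the energy is used only in part (i) of the next lemma.

\begin{lem}\label{spread}
Let $\mathsf w(x,y)$ be one of the words $x$ and $[x,y]$. Let $\cH_I$ be the closed subspace of vectors $v$ such that $\pi(\mathsf w(x,y))v\to v$ as $x,y\to\one$ in $K_I$.
\begin{itemize}
\item[\upshape(i)] $\cH_I$ does not depend on the interval $I$.
\item[\upshape(ii)] Let $v\in\cH$ and $\eps>0$. Suppose that for every $m$ there is a $\one$-neighborhood $U_m\subseteq K_J$ such that $\|\pi(g)v-v\|\le\eps$ whenever $g$ is a product of $m$ values of $\mathsf w$ on $U_m\times U_m$. Then $\mathrm{dist}(v,\cH_J)\le\eps$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Clearly $\pi(k)\cH_I=\cH_{kI}$ for $k\in G$, and $\cH_I\subseteq\cH_J$ for $J\subseteq I$. Suppose that $|J|<|I|$, and let $v\in\cH_I$ and $v'\perp\cH_J$. For $t$ in some open interval we have $J\subseteq r_tI$, so that $\la\pi(\tau_t)v,v'\ra=0$. Because $A$ is bounded below, this function of $t$ extends continuously to the closed upper half-plane and is holomorphic inside. It therefore vanishes identically. Taking $t=0$ gives $\cH_I\subseteq\cH_J$.

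If $I$ and $J$ are disjoint, there is a $k\in G$ with $|kJ|<|kI|$. So $\cH_I\subseteq\cH_J$, and equality holds by symmetry. Finally, any two intervals are joined by a finite chain of intervals in which consecutive members are disjoint.

(ii) Let $X$ be the set of weak operator cluster points of $\pi(\mathsf w(x,y))$ as $x,y\to\one$ in $K_J$. Multiplication is separately weakly continuous, so $\|T_1\cdots T_mv-v\|\le\eps$ for all $m$ and all $T_1,\dots,T_m\in X$. The closed convex hull of $v$ and these vectors is invariant under the contractions in $X$. Its unique element $v'$ of minimal norm is thus fixed by $X$, and $\|v'-v\|\le\eps$. By weak compactness of the unit ball of $\mathrm B(\cH)$, we have $\pi(\mathsf w(x,y))v'\to v'$ weakly. The operators are unitary, so the convergence holds in norm. Hence $v'\in\cH_J$.
\end{proof}

\begin{prp}\label{auto}
Every positive energy representation of $G$ or of $\GW$ is continuous.
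\end{prp}

\begin{proof}
\textbf{Step 1.} Let $v\in\cH$ and $\eps>0$. Choose $I$ and $U$ by Lemma \ref{hump}, and then $J$ and the $U_m$ by Lemma \ref{bip}. The hypothesis of Lemma \ref{spread}(ii) holds for $\mathsf w=[x,y]$, with $2\eps$ in place of $\eps$. Since $\cH_J$ is independent of $J$ and $\eps$ is arbitrary, $v\in\cH_J$. So for every interval $I$,
\begin{equation}\label{comm}
\pi([x,y])\to\one\ \text{ strongly as }x,y\to\one\text{ in }K_I .
\end{equation}

\textbf{Step 2.} If $K=G$, then continuity follows from \eqref{comm} and Lemmas \ref{herman} and \ref{center}.

\textbf{Step 3.} Let $K=\GW$, $v\in\cH$ and $\eps>0$. By \eqref{comm}, there is an open $\one$-neighborhood $U\subseteq K_{[-1,1]}$ with $\|\pi([x,y])v-v\|\le\eps$ for $x,y\in U$. Lemmas \ref{tree} and \ref{center} give an interval $J$ and a $\one$-neighborhood $U'\subseteq K_J$ with $\|\pi(g)v-v\|\le3\eps$ for $g\in U'$. Choose $U_m$ with $(U_m)^m\subseteq U'$, and apply Lemma \ref{spread} with $\mathsf w=x$. As in Step 1, we conclude that $\pi$ is continuous on every $K_I$. Lemma \ref{frag} completes the proof.
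\end{proof}

\section{Classification and maximality}\label{sec-main}

We can now classify the positive energy representations of both groups.

\begin{thm}\label{main}
Let $K$ be $\mathsf{Vir}$ or $\mathsf{Vir}_{\WP}$, and let $\pi:K\to\mathrm U(\cH)$ be a positive energy representation of the abstract group $K$.
\begin{itemize}
\item[\upshape(i)] $\pi$ is strongly continuous, and it is a direct sum of representations $\pi_\mu$.
\item[\upshape(ii)] If $\cH$ is separable, then
\[
\pi\cong\pi_{\mu_1}\oplus2\pi_{\mu_2}\oplus3\pi_{\mu_3}\oplus\cdots\oplus\infty\,\pi_{\mu_\infty}
\]
as representations of $K$, for mutually singular finite measures $\mu_n$ on $\widehat H_+$ that are unique up to equivalence.
\item[\upshape(iii)] Restriction is a bijection from the positive energy representations of $\mathsf{Vir}_{\WP}$ on $\cH$ to those of $\mathsf{Vir}$ on $\cH$. It preserves the spaces of intertwining operators.
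\end{itemize}
\end{thm}

\begin{proof}
Continuity is Proposition \ref{auto}. Statement (iii) then follows from Proposition \ref{extend} and the density of $G$ in $\GW$. For $K=G$, the decompositions in (i) and (ii) follow from Theorem \ref{known}. By (iii) and Proposition \ref{extend}, they carry over to $\GW$.
\end{proof}

\begin{rmk}\label{sobolev}
For $s>3/2$, the map $\phi\mapsto\log\phi'$ is continuous from $\mathcal D^s(S^1)$ to $H^{s-1}\subseteq H^{1/2}$. So $\mathcal D^s(S^1)$ embeds continuously in $\WP(S^1)$. The same holds for the group $\Diff^r(S^1)_+$ of diffeomorphisms of H\"older class $C^r$, when $r>3/2$. Hence every positive energy representation of $\mathsf{Vir}$ extends continuously to the preimages of these groups in $\mathsf{Vir}_{\WP}$. The map $\phi\mapsto\pi_{c,h}(\phi,0)$ is the multiplier representation with Bott cocycle asked for in \cite[Sec.~5]{CDIT}. The version of the cocycle used in \cite{FH} differs from a multiple of $B$ by a multiple of the coboundary of the continuous function $m$.
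\end{rmk}

The group $Z$ acts by scalars in $\pi_\chi$. So $\pi_\chi$ induces a homomorphism $\overline\pi_\chi$ from $\WP(S^1)$ to the projective unitary group $\mathrm{PU}(\cH_\chi)$, which we equip with the strong topology. Our last theorem shows that the extension in Theorem \ref{main} is optimal.

\begin{thm}\label{max}
Let $\chi\in\widehat H_+$ with $\chi\ne(0,0)$.
\begin{itemize}
\item[\upshape(i)] The map $\overline\pi_\chi$ is an isomorphism of topological groups from $\WP(S^1)$ onto the closure of $\overline\pi_\chi(\Diff(S^1)_+)$ in $\mathrm{PU}(\cH_\chi)$.
\item[\upshape(ii)] Let $\mu$ be Lebesgue measure on $[1,2]^2\subseteq\widehat H_+$. Then $\pi_\mu$ is an isomorphism of topological groups from $\mathsf{Vir}_{\WP}$ onto the closure of $\pi_\mu(\mathsf{Vir})$ in the unitary group.
\item[\upshape(iii)] Let $r\ge1$. The restriction of $\overline\pi_\chi$ to $\Diff(S^1)_+$ extends to a homomorphism of abstract groups $\Diff^r(S^1)_+\to\mathrm{PU}(\cH_\chi)$ if and only if $r>3/2$.
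\end{itemize}
\end{thm}

\begin{proof}
(i) By Propositions \ref{extend} and \ref{converse}, $\overline\pi_\chi$ is a homeomorphism onto its image. A subgroup of a Polish group that is Polish in the relative topology is closed. So the image is closed, and the image of $\Diff(S^1)_+$ is dense in it.

(ii) Suppose that $\pi_\mu(g_n)\to\one$. By Proposition \ref{converse}, $g_n=z_nk_n$ with $z_n\in Z$ and $k_n\to\one$. Hence $\pi_\mu(z_n)\to\one$. The element $\rho_{2\pi k}(\id,a)\in Z$ acts in $\pi_{c,h}$ by $\exp\big(i(2\pi kh-ac/24\pi)\big)$. The Fourier transform of $\mu$ is close to $1$ only near the origin, so $z_n\to\one$. Now conclude as in (i).

(iii) For $r>3/2$, see Remark \ref{sobolev}. For the converse, it suffices to rule out an extension $\sigma$ to $\Diff^{3/2}(S^1)_+$. Let $I_n$ be the intervals from the proof of Lemma \ref{hump}. Choose smooth diffeomorphisms $S_n$ supported in $I_n$ with $S_n\to\id$ in $\Diff(S^1)_+$, and intervals $J_n\subseteq I_n$ with $S_nJ_n\cap J_n=\varnothing$.

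The function $\sum_k2^{-3k/2}\sin(2^kx)$ is of class $C^{3/2}$, and its derivative is not of class $H^{1/2}$ on any interval. Cutting it off, multiplying by a small constant and mollifying, we obtain smooth diffeomorphisms $f_n$ supported in $J_n$ such that
\[
\|f_n-\id\|_{C^{3/2}}\le2^{-n-1},\qquad\iint_{J_n\times J_n}\frac{|\log f_n'(x)-\log f_n'(y)|^2}{|e^{ix}-e^{iy}|^2}\,dx\,dy\ge1 .
\]
Then $f:=\prod_nf_n$ belongs to $\Diff^{3/2}(S^1)_+$. The commutator $[f,S_n]=[f_n,S_n]$ is smooth and equals $f_n$ on $J_n$. By \eqref{douglas}, it does not tend to $\id$ in $\WP(S^1)$. On the other hand,
\[
\overline\pi_\chi([f,S_n])=[\sigma(f),\overline\pi_\chi(S_n)]\to\one .
\]
This contradicts (i).
\end{proof}

\begin{rmk}
Suppose that $\Diff(S^1)_+$ is a dense subgroup of a topological group $T$, and that some nontrivial $\overline\pi_\chi$ extends continuously to $T$. By Theorem \ref{max}(i), the extension factors through a continuous homomorphism $T\to\WP(S^1)$. In this sense $\WP(S^1)$ is the largest possible group. For arbitrary abstract groups of homeomorphisms containing $\Diff(S^1)_+$, we do not settle whether an extension forces the group to lie in $\WP(S^1)$. Theorem \ref{max}(iii) does rule out every group that contains $\Diff^{3/2}(S^1)_+$, such as the group of quasisymmetric homeomorphisms.
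\end{rmk}

\begin{thebibliography}{99}

\bibitem{AST} A. Alekseev, S. Shatashvili, L. Takhtajan, \emph{Berezin quantization, conformal welding and the Bott--Virasoro cocycle}, Ann. Henri Poincar\'e 25 (2024).

\bibitem{Av} A. Avila, \emph{Distortion elements in $\Diff^\infty(\R/\Z)$}, arXiv:0808.2334.

\bibitem{Be} F. A. Berezin, \emph{The Method of Second Quantization}, Academic Press, 1966.

\bibitem{BIP} D. Burago, S. Ivanov, L. Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008).

\bibitem{CDIT} S. Carpi, S. Del Vecchio, S. Iovieno, Y. Tanimoto, \emph{Positive energy representations of Sobolev diffeomorphism groups of the circle}, Anal. Math. Phys. 11 (2021), no.~12; arXiv:1808.02384.

\bibitem{DIT} S. Del Vecchio, S. Iovieno, Y. Tanimoto, \emph{Solitons and nonsmooth diffeomorphisms in conformal nets}, Comm. Math. Phys. 375 (2020); arXiv:1811.04501.

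\bibitem{FH} C. J. Fewster, S. Hollands, \emph{Quantum energy inequalities in two-dimensional conformal field theory}, Rev. Math. Phys. 17 (2005).

\bibitem{GW} R. Goodman, N. R. Wallach, \emph{Projective unitary positive-energy representations of $\Diff(S^1)$}, J. Funct. Anal. 63 (1985).

\bibitem{He} M. R. Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES 49 (1979).

\bibitem{KR} V. G. Kac, A. K. Raina, \emph{Bombay Lectures on Highest Weight Representations of Infinite Dimensional Lie Algebras}, World Scientific, 1987.

\bibitem{Man} K. Mann, \emph{Automatic continuity for homeomorphism groups and applications}, Geom. Topol. 20 (2016).

\bibitem{Mat} J. N. Mather, \emph{Commutators of diffeomorphisms II}, Comment. Math. Helv. 50 (1975).

\bibitem{NaSu} S. Nag, D. Sullivan, \emph{Teichm\"uller theory and the universal period mapping via quantum calculus and the $H^{1/2}$ space on the circle}, Osaka J. Math. 32 (1995).

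\bibitem{NS} K.-H. Neeb, H. Salmasian, \emph{Classification of positive energy representations of the Virasoro group}, Int. Math. Res. Not. (2015); arXiv:1402.6572.

\bibitem{Ner} Yu. A. Neretin, \emph{The group of diffeomorphisms of the circle: reproducing kernels and analogs of spherical functions}, arXiv:1601.02148.

\bibitem{RS} C. Rosendal, S. Solecki, \emph{Automatic continuity of homomorphisms and fixed points on metric compacta}, Israel J. Math. 162 (2007).

\bibitem{Se} G. Segal, \emph{Unitary representations of some infinite dimensional groups}, Comm. Math. Phys. 80 (1981).

\bibitem{Sh} Y. Shen, \emph{Weil--Petersson Teichm\"uller space}, Amer. J. Math. 140 (2018).

\bibitem{TT} L. A. Takhtajan, L.-P. Teo, \emph{Weil--Petersson metric on the universal Teichm\"uller space}, Mem. Amer. Math. Soc. 183 (2006).

\bibitem{Ts} T. Tsuboi, \emph{On the foliated products of class $C^1$}, Ann. of Math. 130 (1989).

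\bibitem{Ze} C. Zellner, \emph{On the existence of regular vectors}, arXiv:1510.08727.

\end{thebibliography}

\end{document}
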